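# Optimal Rounding for Hypergraph and Vertex Sparsest Cut with General Demands

Claude

*Autonomous unpublished manuscript*

## Abstract

In graphs, Sparsest Cut with $k$ demand pairs can be approximated within $O(\sqrt{\log k})$, by a theorem of Chang, Naor and Ren. In hypergraphs, semidefinite rounding has lost a further factor $\sqrt{\log r}$, where $r$ is the size of the largest hyperedge. For large hyperedges, and for vertex cuts in graphs of large degree, it has therefore done no better than the $O(\log k)$ guarantee of linear programming.

We give a randomized polynomial time $O(\sqrt{\log k})$-approximation for hypergraphs of arbitrary rank, and hence for vertex cuts. The algorithm rounds a new semidefinite relaxation, which charges each hyperedge for the projection of the entire solution onto the affine hull of that hyperedge. We show that the integrality gap of this relaxation is $\Theta(\sqrt{\log k})$.

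The rounding is a random line embedding that applies to every finite subset of Euclidean space. Its analysis combines regularized Gaussian maxima with an information-theoretic martingale argument. It does not use the Arora–Rao–Vazirani structure theorem, and it gives a short self-contained proof of the optimal bound for graphs as a special case.

## 1 Introduction

Sparsest Cut asks for a bipartition that cuts little capacity relative to the demand it separates. For graphs with $k$ demand pairs, linear programming gives an $O(\log k)$-approximation [LLR95, AR98]. A sequence of works on the Goemans–Linial semidefinite program [ARV09, CGR08, ALN08, CNR25] brought this down to $O(\sqrt{\log k})$, which matches the integrality gap of that program [NY18].

The problem extends naturally to a hypergraph $H=(V,E,w)$ with non-negative weights and demand pairs $\{s_i,t_i\}$ of values $D_i>0$. Let $\partial S$ be the set of hyperedges that meet both $S$ and $V\setminus S$, and let $D(S)$ be the total demand of the pairs that $S$ separates. Define

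$$\Phi(S):=\frac{w(\partial S)}{D(S)},\qquad \Phi_H:=\min_{S:\,D(S)>0}\Phi(S).$$

This formulation also captures vertex cuts in graphs, with vertex degrees in the role of hyperedge sizes.

In their work on the hypergraph Laplacian, Chan, Louis, Tang and Zhang [CLTZ18] gave an $O(\sqrt{\log k\log r}\,\log\log k)$-approximation, where $r=\max_e|e|$. Substituting the embedding of [CNR25] in their argument gives $O(\sqrt{\log k\log r})$. Linear programming gives $O(\log k)$ for every $r$ [FHL08, CKRV15]. So in the regime $r=n^{\Omega(1)}$, which [CLTZ18] single out as the practically relevant one, the semidefinite bound offers no improvement.

The loss has a simple source. One first embeds the solution into Hilbert space and then projects onto a random line. Each step costs the square root of a logarithm, and the second is unavoidable for Euclidean point sets, up to lower order factors [MR01].

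Our main contribution is a relaxation and a rounding procedure that pay only once. Hypergraphs of every rank then have the same approximation guarantee as graphs.

### 1.1 Related Work

For uniform and product demands, $O(\sqrt{\log n})$-approximations are known for graphs [ARV09], vertex cuts [FHL08], hypergraphs [LM14] and polymatroidal networks [CL24]. These problems involve a single distance scale, whereas general demands involve all scales at once. Jozefiak and Shepherd [JS23] study general demands in hypergraphs through diversity embeddings. Veldt [Vel23] studies cardinality-based hyperedge costs. Spalding-Jamieson [Spa26] determines the optimal average distortion of line embeddings of Euclidean metrics. Recent preprints [OAI26] report constant-factor hardness and a nearly $\sqrt{\log n}$ integrality gap for uniform demands in graphs; we do not use them.

Several of our ingredients have precedents.

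- Concentration of Gaussian maxima drives Rothvoss's proof [Rot16] of the structure theorem of [ARV09].
- Telescoping the growth of balls over scales is the idea of measured descent [KLMN05]. Paying only the square root of the local growth at each scale is the insight of [CNR25].
- Russo and Zou [RZ16] bound selection bias by mutual information, and Asadi, Abbe and Verdú [AAV18] chain such bounds. Lemma 4.2 is a martingale argument in this spirit.
- Günlük [Gün07] introduced bounds in terms of a vertex cover of the demand graph.

## 2 Notation

Let $n=|V|$. We fix a set $T\subseteq V$ of *terminals* that contains at least one endpoint of every demand pair, and write $k:=|T|$ and $\Lambda:=1+\ln k$. We can take $k$ to be at most the number of demand pairs, or at most twice the vertex cover number of the demand graph. All constants in $O(\cdot)$ are absolute.

We work with vectors $v_x\in\mathbb R^n$ for $x\in V$, and $|\cdot|$ denotes the Euclidean norm. For $X\subseteq V$, put $\operatorname{dist}(z,X):=\min_{x\in X}|z-v_x|$. For a probability distribution $p$ on vertices, put $v_p:=\sum_y p_yv_y$. Its entropy is $\mathsf H(p)$, and $\mathsf{KL}$ denotes relative entropy. For $f:V\to\mathbb R$, put $\operatorname{osc}_e f:=\max_{u,u'\in e}|f(u)-f(u')|$.

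**Shadows.** For non-empty $e\subseteq V$, let $\Pi_e$ be the orthogonal projection onto $L_e:=\operatorname{span}\{v_u-v_{u'}:u,u'\in e\}$. The *shadow* of $e$ is

$$\ell(e):=\max_{y,z\in V}|\Pi_e(v_y-v_z)|^2 .$$

The maximum is over all vertices, including those outside $e$. For $u,u'\in e$, $h\in L_e$ and any distributions $p,q$, we have

$$|v_u-v_{u'}|^2\le \ell(e),\qquad |\langle h,v_p-v_q\rangle|\le \sqrt{\ell(e)}\,|h|. \tag{2.1}$$

We use two standard facts.

**Fact 2.1 (Gaussian inequalities; see [BLM13]).** Let $g$ have the standard Gaussian law $\mathcal N$, and let $F$ be $L$-Lipschitz with $\mathbb E F(g)=0$. Then:

1. $(\mathbb E F(g)^4)^{1/4}=O(L)$.
2. $\int F\,d\nu\le L\sqrt{2\,\mathsf{KL}(\nu\|\mathcal N)}$ for every probability measure $\nu$.
3. $\mathbb E[\langle a,g\rangle F(g)]=\mathbb E\langle a,\nabla F(g)\rangle$ for every vector $a$.

**Fact 2.2 (Contraction principle [LT91]).** For vectors $x_j$ in a normed space, reals $|\alpha_j|\le1$ and independent uniform signs $\varepsilon_j$, we have $\mathbb E\|\sum_j\varepsilon_j\alpha_jx_j\|\le\mathbb E\|\sum_j\varepsilon_jx_j\|$.

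## 3 Overview of Results

### 3.1 Sparsest Cut with General Demands

**Theorem 3.1.** There is a randomized polynomial time algorithm that, for a hypergraph with hyperedges of any size and arbitrary demands, returns with high probability a set $S$ with
$$\Phi(S)=O\big(\sqrt{1+\ln k}\big)\cdot\Phi_H .$$

The relaxation in [CLTZ18] charges a hyperedge its squared diameter. Ours (SDP 7.1) charges it its shadow. We determine the integrality gap up to a constant.

**Theorem 3.2.** For $k\ge2$, the worst integrality gap of SDP 7.1 over instances with at most $k$ terminals is $\Theta(\sqrt{\log k})$.

### 3.2 Line Embeddings

Both theorems follow from a geometric statement. It makes no assumption on the vectors, not even the $\ell_2^2$ triangle inequality.

**Theorem 3.3 (Line Embedding).** There are absolute constants $c,C>0$ with the following property. Given vectors $(v_x)_{x\in V}$ and a set $T\subseteq V$ of size $k\geq 1$, one can sample in polynomial time a function $f:V\to\mathbb R$ such that:

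(a) for all $s\in T$ and $t\in V$,
$$\Pr\big[\,|f(s)-f(t)|\ge c\,|v_s-v_t|^2\,\big]\ge c;$$

(b) for every non-empty $e\subseteq V$,
$$\mathbb E\operatorname{osc}_e f\le C\sqrt{1+\ln k}\cdot\ell(e).$$

### 3.3 Vertex Cuts and Cardinality-Based Costs

A *vertex cut* in a graph with vertex costs is a partition $(V_1,U,V_2)$ of the vertices with no edge between $V_1$ and $V_2$. It separates a pair if one endpoint is in $V_1\cup U$ and the other is in $V_2\cup U$. Its sparsity is the cost of $U$ divided by the separated demand.

**Corollary 3.4.** The sparsest vertex cut with general demands can be approximated within $O(\sqrt{1+\ln k})$ in randomized polynomial time, with no restriction on degrees.

**Corollary 3.5.** Theorem 3.1 remains true if each hyperedge $e$ costs $c_e(\min\{|e\cap S|,|e\setminus S|\})$, where $c_e$ is a given non-decreasing concave function with $c_e(0)=0$.

### 3.4 Discussion

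Here is the idea informally. Suppose first that squared distances form a metric of diameter one and that $T=V$. For a Gaussian vector $g$, the function
$$F(x)=\max_y\big(\langle g,v_y\rangle-\sigma|v_x-v_y|^2\big)$$
is $\sigma$-Lipschitz in this metric. When $\sigma$ is a large multiple of $\sqrt{\log k}$, the maximizing vector is typically close to $v_x$. That vector is the gradient of $F(x)$ with respect to $g$. Hence $F(x)$ fluctuates like $\langle g,v_x\rangle$, and $F$ separates distant pairs.

For general demands we add independent functions of this type, one for each scale, with slopes $\sigma_j$ that satisfy $\sum_j\sigma_j^2=O(\log k)$ near every point. On a single edge the contributions cancel, leaving $(\sum_j\sigma_j^2)^{1/2}$. In a large hyperedge, however, some vertex might align with all scales simultaneously, which would cost $\sum_j\sigma_j$. A bounded shadow prevents this for linear functions. Our functions are not linear on a hyperedge, and Lemma 4.2 shows that the cancellation survives with only a constant loss.

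Our optimality claim concerns the relaxation; we prove no hardness of approximation. We also do not determine whether the same ratio is attainable with the squared-diameter relaxation, or for directed and general polymatroidal networks.

### 3.5 Organization

Section 4 introduces the regularized maxima and proves the cancellation lemma. Section 5 constructs $f$ and proves Theorem 3.3(a). Section 6 proves Theorem 3.3(b). Section 7 derives the algorithmic results.

## 4 Regularized Gaussian Maxima

Fix a non-empty $Y\subseteq V$, vectors $\psi_y\in\mathbb R^n$ for $y\in Y$, and a *temperature* $\theta>0$. Write $\psi_p:=\sum_yp_y\psi_y$. For $g,z\in\mathbb R^n$, define

$$\varphi(g,z):=\max_{p}\Big\{\langle z,v_p\rangle+\sqrt\theta\,\langle g,\psi_p\rangle+\theta\,\mathsf H(p)-\tfrac14\Big(\sum_yp_y|v_y|^2+|v_p|^2+|\psi_p|^2\Big)\Big\}, \tag{4.1}$$

where $p$ ranges over distributions on $Y$. Because of the entropy term, the maximizer $p(g,z)$ is unique and has full support. The function $\varphi$ is a maximum of affine functions of $(g,z)$ with a unique maximizer. It is therefore convex and continuously differentiable, with

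$$\nabla_z\varphi=v_{p(g,z)},\qquad \nabla_g\varphi=\sqrt\theta\,\psi_{p(g,z)}. \tag{4.2}$$

**Lemma 4.1 (Stability).** If $p=p(g,z)$ and $q=p(g,z')$, then
$$|\psi_p-\psi_q|\le|z-z'|\qquad\text{and}\qquad \theta\,\mathsf{KL}(p\|q)\le\langle z-z',v_p-v_q\rangle .$$

*Proof.* Let $J_z$ denote the objective in (4.1). Its derivative along the simplex vanishes at $p$, so
$$J_z(p)-J_z(q)=\tfrac14|v_p-v_q|^2+\tfrac14|\psi_p-\psi_q|^2+\theta\,\mathsf{KL}(q\|p).$$
Adding the corresponding identity for $J_{z'}(q)-J_{z'}(p)$ gives
$$\langle z-z',v_p-v_q\rangle=\tfrac12|v_p-v_q|^2+\tfrac12|\psi_p-\psi_q|^2+\theta\big(\mathsf{KL}(p\|q)+\mathsf{KL}(q\|p)\big).$$
This proves the second claim. The first follows because the left side is at most $\frac12|z-z'|^2+\frac12|v_p-v_q|^2$. ∎

For independent standard Gaussian vectors $g,g'$, we call
$$G(z):=\varphi(g,z)-\varphi(g',z)$$
a *field* at temperature $\theta$. It has three properties.

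- **(G1)** Exchanging $g$ and $g'$ negates $G$. In particular, $\mathbb E G(z)=0$ for fixed $z$.
- **(G2)** For fixed $z,z'$, the difference $G(z)-G(z')$ is a $\sqrt{2\theta}\,|z-z'|$-Lipschitz function of $(g,g')$. This follows from (4.2) and Lemma 4.1.
- **(G3)** For $u,u'\in e$, we have $|G(v_u)-G(v_{u'})|\le\ell(e)$. To see this, integrate (4.2) along the segment and use (2.1).

By (G3), a weighted sum of fields oscillates on $e$ by at most $\ell(e)$ times the $\ell_1$-norm of the weights. The next lemma replaces this by the $\ell_2$-norm, with no dependence on $|e|$.

**Lemma 4.2 (Cancellation).** Let $G_1,\dots,G_m$ be independent fields, with arbitrary sets $Y$ and vectors $\psi$, whose temperatures satisfy $\theta_{j+1}\le\theta_j/4$. For every $e\subseteq V$, $u_0\in e$ and $a_1,\dots,a_m\ge0$,
$$\mathbb E\max_{u\in e}\sum_ja_j\big(G_j(v_u)-G_j(v_{u_0})\big)\le6\,\ell(e)\Big(\sum_ja_j^2\Big)^{1/2}.$$

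*Proof.* Write $\ell=\ell(e)$. Let $\gamma_j=(g_j,g_j')$ be the Gaussians defining $G_j$, and let $p_j(\cdot,\cdot)$ be the associated maximizer in (4.1). Let $Z=v_u$ for the maximizing $u\in e$, with ties broken in a fixed order. By (G1), the quantity to bound is $\sum_ja_j\,\mathbb E G_j(Z)$.

Given all the Gaussians, sample $y_j\sim p_j(g_j,Z)$ independently for each $j$. Let $\mathcal F_j$ be generated by $\gamma_1,y_1,\dots,\gamma_j,y_j$, and let $\mathcal F_0$ be trivial. Put
$$Z_j:=\mathbb E[Z\mid\mathcal F_j],\qquad \delta_j^2:=\mathbb E|Z_j-Z_{j-1}|^2 .$$
Each $Z_j$ lies in the convex hull of $\{v_u:u\in e\}$. Orthogonality of martingale increments gives
$$\sum_j\delta_j^2\le\mathbb E|Z-v_{u_0}|^2\le\ell. \tag{4.3}$$

**Step 1: replacing $Z$ by $Z_{j-1}$.** Let $p=p_j(g_j,Z)$ and $q=p_j(g_j',Z_{j-1})$. Apply convexity at $Z$ to the first term of $G_j$, and at $Z_{j-1}$ to the second. This gives
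$$G_j(Z)-G_j(Z_{j-1})\le\langle Z-Z_{j-1},\,v_p-v_q\rangle .$$
Given all the Gaussians and $y_1,\dots,y_{j-1}$, the vector $v_{y_j}$ has mean $v_p$. So we may replace $v_p$ by $v_{y_j}$ under the expectation. Both $v_{y_j}$ and $v_q$ are $\mathcal F_j$-measurable, so we may then replace $Z$ by $Z_j$. By (2.1),
$$\mathbb E\big[G_j(Z)-G_j(Z_{j-1})\big]\le\mathbb E\langle Z_j-Z_{j-1},\,v_{y_j}-v_q\rangle\le\sqrt\ell\,\delta_j. \tag{4.4}$$

**Step 2: the first $i$ samples reveal little about later Gaussians.** Fix $1\le i<j$, and let $\nu$ be the conditional law of $\gamma_j$ given $\mathcal F_i$. We claim that
$$\mathbb E\,\mathsf{KL}(\nu\|\mathcal N)\le\frac{4\ell}{3\theta_i}. \tag{4.5}$$

Let $P$ be the joint law of all the Gaussians and $y_1,\dots,y_i$. Let $P'$ be the law obtained by instead sampling $y_b\sim p_b(g_b,v_{u_0})$ for each $b\le i$. By Lemma 4.1 and (2.1),
$$\mathsf{KL}(P\|P')=\sum_{b\le i}\mathbb E\,\mathsf{KL}\big(p_b(g_b,Z)\,\|\,p_b(g_b,v_{u_0})\big)\le\sum_{b\le i}\frac{\ell}{\theta_b}\le\frac{4\ell}{3\theta_i}.$$
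Under $P'$, the vector $\gamma_j$ is standard Gaussian and independent of $W:=(\gamma_1,y_1,\dots,\gamma_i,y_i)$. Restrict both laws to $(W,\gamma_j)$. Data processing and the chain rule then give $\mathbb E\,\mathsf{KL}(\nu\|\mathcal N)\le\mathsf{KL}(P\|P')$, which proves (4.5).

**Step 3: chaining.** Condition on $\mathcal F_i$, which fixes $Z_i$ and $Z_{i-1}$. By (G1) and (G2), Fact 2.1(2) applies to $G_j(Z_i)-G_j(Z_{i-1})$ as a function of $\gamma_j$. With Cauchy–Schwarz and (4.5), we obtain
$$\mathbb E\big[G_j(Z_i)-G_j(Z_{i-1})\big]\le 2\sqrt{\theta_j}\;\mathbb E\Big[|Z_i-Z_{i-1}|\sqrt{\mathsf{KL}(\nu\|\mathcal N)}\Big]\le3\sqrt\ell\;2^{i-j}\delta_i .$$
Since $Z_0$ is deterministic, $\mathbb E G_j(Z_0)=0$. Summing over $i<j$ and adding (4.4) yields
$$\mathbb E G_j(Z)\le3\sqrt\ell\sum_{i\le j}2^{i-j}\delta_i .$$
Convolution with $(1,\frac12,\frac14,\dots)$ has $\ell_2$ operator norm at most $2$. The lemma follows from Cauchy–Schwarz and (4.3). ∎

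## 5 Constructing the Line Embedding

The construction uses absolute constants $B$, $Q\ge4$ and $M\ge1$. They are fixed in the proof of Lemma 5.3.

### 5.1 Scales and Growth

Let $N(z,R)$ be the number of terminals within distance $R$ of the point $z$, and write $N(y,R):=N(v_y,R)$. A *scale* is a number $\rho=2^i$ with $i\in\mathbb Z$. The *growth* of a terminal $y$ at scale $\rho$ is
$$\kappa(y,\rho):=\sup_{R\ge1}\frac1R\ln\frac{N(y,R\rho)}{N(y,\rho)}\in[0,\ln k].$$
Let $\sigma(y,\rho)$ be the least $\sigma\in\{1,2,4,\dots\}$ with $\sigma^2\ge\kappa(y,\rho)$. Then $\sigma(y,\rho)\le2\sqrt\Lambda$.

Put $\kappa_0:=(\ln2)/(4Q)$. An *index* is a pair $j=(\rho_j,\sigma_j)$ for which
$$X_j:=\{y\in T:\ \kappa(y,\rho_j)\ge\kappa_0,\ \sigma(y,\rho_j)=\sigma_j\}$$
is non-empty. For $y\in X_j$, we have $\sigma_j^2\le4\kappa(y,\rho_j)/\kappa_0$. Let $Y_j$ be a maximal subset of $X_j$ whose pairwise distances exceed $2\rho_j$.

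**Lemma 5.1 (Growth).**

1. For every point $z$, the sum of $\sigma_j^2$ over the indices with $\operatorname{dist}(z,X_j)\le\frac34\rho_j$ is $O(\Lambda)$.
2. For $y_0\in Y_j$ and $R\ge0$, at most $\exp(2\sigma_j^2(R+1))$ points of $Y_j$ are within distance $R\rho_j$ of $v_{y_0}$.

*Proof.* (1) Let $\lambda(R):=\ln\max\{1,N(z,R)\}$, a non-decreasing function with values in $[0,\ln k]$. Suppose that a terminal $y$ satisfies $|z-v_y|\le\frac34\rho$. Then $\ln N(y,\rho)\ge\lambda(\rho/4)$. For $2^i\le R\le2^{i+1}$, we also have $\ln N(y,R\rho)\le\lambda(2^{i+2}\rho)$. Hence
$$\kappa(y,\rho)\le K(\rho):=\sum_{i\ge0}2^{-i}\big(\lambda(2^{i+2}\rho)-\lambda(\rho/4)\big).$$
The indices at scale $\rho$ have distinct powers of two as their values $\sigma_j$, so together they contribute $O(K(\rho))$. By telescoping,
$$\sum_\rho K(\rho)\le\sum_{i\ge0}2^{-i}(i+4)\ln k=10\ln k .$$

(2) Write $(\rho,\sigma)=(\rho_j,\sigma_j)$. Each point $y$ being counted satisfies
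$$N(y_0,\rho)\le N(y,(R+1)\rho)\le e^{\sigma^2(R+1)}N(y,\rho).$$
The balls of radius $\rho$ around these points are disjoint. Together they contain at most $N(y_0,(R+1)\rho)\le e^{\sigma^2(R+1)}N(y_0,\rho)$ terminals. The claim follows. ∎

Taking $z=v_y$ in part (1) shows that there are $O(k\Lambda)$ indices. They are easy to list, because $\kappa(y,\rho)\ge\kappa_0$ forces a terminal at distance between $\rho$ and $\Lambda\rho/\kappa_0$ from $v_y$.

### 5.2 The Embedding

Fix a twice continuously differentiable $\omega:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,\frac1{16}]$ and $0$ on $[\frac18,\infty)$, for instance a piecewise polynomial.

> **Algorithm 1 (Line Embedding).** Perform steps 1–3 independently for each index $j=(\rho,\sigma)$.
>
> 1. **Field.** Compute vectors $(\psi_x)_{x\in V}$ with
> $$\langle\psi_x,\psi_y\rangle=\rho^2\exp\big(-|v_x-v_y|^2/(B\rho^2)\big).$$
> They exist because the Gaussian kernel is positive semidefinite. Sample the field $G_j$ with set $Y_j$, these vectors, and temperature $\theta_j:=\rho^2/\sigma^2$.
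> 2. **Cutoff.** With $\eta_j:=\rho^2/(16\Lambda)$, put
> $$q_j(z):=-\eta_j\ln\sum_{y\in X_j}e^{-|z-v_y|^2/\eta_j},\qquad \chi_j(z):=\omega\big(q_j(z)/\rho^2\big).$$
> 3. **Truncation.** Put
> $$S_j(z):=M\sigma\rho^2\sin\frac{G_j(z)}{M\rho^2},\qquad f_j(x):=\chi_j(v_x)\,S_j(v_x).$$
> 4. **Output.** For an independent uniform sign $\varepsilon$, put $f_0(x):=\varepsilon\operatorname{dist}(v_x,T)^2$. Return $f:=f_0+\sum_jf_j$.

The algorithm solves polynomially many concave maximization problems over a simplex.

Since $\operatorname{dist}(z,X_j)^2-\rho^2/16\le q_j(z)\le\operatorname{dist}(z,X_j)^2$, we have
$$\chi_j(z)=1\ \text{ if }\operatorname{dist}(z,X_j)\le\rho/4,\qquad \chi_j(z)=0\ \text{ if }\operatorname{dist}(z,X_j)\ge\rho/2. \tag{5.1}$$
In particular, $\chi_j(z)>0$ implies $\operatorname{dist}(z,Y_j)\le3\rho$.

By (4.2), $\sigma G_j(z)$ is a $\sqrt2\rho^2$-Lipschitz function of $(g,g')$. Fact 2.1(1) therefore gives
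$$\big(\mathbb E S_j(z)^4\big)^{1/4}\le\big(\mathbb E(\sigma G_j(z))^4\big)^{1/4}=O(\rho^2), \tag{5.2}$$
with a constant that does not depend on $B$, $Q$ or $M$.

### 5.3 Separating Demand Pairs

In the next two lemmas we fix an index $j=(\rho,\sigma)$ and drop it from the notation. We first show that the maximizer in (4.1) stays close to $z$.

**Lemma 5.2 (Locality).** There is an absolute constant $A$, independent of $B,Q,M$, such that $\operatorname{dist}(z,Y)\le3\rho$ implies
$$\mathbb E\sum_yp_y(g,z)\,|z-v_y|^2\le A\rho^2 .$$

*Proof.* Subtracting $|z|^2/2$ turns the objective in (4.1) into
$$J(p)=\sqrt\theta\langle g,\psi_p\rangle+\theta\mathsf H(p)-\tfrac14\sum_yp_y|z-v_y|^2-\tfrac14|z-v_p|^2-\tfrac14|\psi_p|^2 .$$
Let $p=p(g,z)$, and choose $y_0\in Y$ within distance $3\rho$ of $z$. Comparison with the point mass at $y_0$ gives $\mathbb E J(p)\ge-5\rho^2$.

In the other direction, the Gibbs variational inequality gives
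$$J(p)+\tfrac18\sum_yp_y|z-v_y|^2\le\theta\ln\sum_{y\in Y}\exp\Big(\frac{\langle g,\psi_y\rangle}{\sqrt\theta}-\frac{|z-v_y|^2}{8\theta}\Big).$$
For an integer $R\ge0$, Lemma 5.1(2) shows that at most $e^{2\sigma^2(R+5)}$ points of $Y$ satisfy $R\rho\le|z-v_y|<(R+1)\rho$. Also, $\mathbb E e^{\langle g,\psi_y\rangle/\sqrt\theta}=e^{\sigma^2/2}$. By Jensen's inequality, the expectation of the right side is at most
$$\theta\ln\sum_{R\ge0}e^{\sigma^2(2R+11-R^2/8)}\le\theta\sigma^2\ln\sum_{R\ge0}e^{2R+11-R^2/8}=O(\rho^2),$$
where we used $\sigma\ge1$ and $\theta\sigma^2=\rho^2$. Combining the two estimates proves the lemma. ∎

**Lemma 5.3 (Separation).** For suitable absolute constants $B,Q,M$, the following holds. If $\chi(v_x)=1$ and $|v_x-v_{x'}|\ge Q\rho$, then $|f_j(x)-f_j(x')|\ge\rho^2/4$ with probability $\Omega(1)$.

*Proof.* Set $B:=8A$, and choose $Q\ge4$ such that $4A/Q^2+e^{-Q^2/(4B)}\le\frac18$. Let $\xi:=\langle g,\psi_x\rangle/\rho$, a standard Gaussian variable. By Fact 2.1(3) and (4.2), for every $z$,
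$$\mathbb E[\xi\,\sigma G(z)]=\rho^2\;\mathbb E\sum_yp_y(g,z)\,e^{-|v_x-v_y|^2/(B\rho^2)} . \tag{5.3}$$

For $z=v_x$, Lemma 5.2 and the inequality $e^{-a}\ge1-a$ show that (5.3) is at least $\frac78\rho^2$.

Now suppose that $\chi(v_{x'})>0$, and take $z=v_{x'}$. By Lemma 5.2 and Markov's inequality, the points farther than $Q\rho/2$ from $v_{x'}$ have expected mass at most $4A/Q^2$. All other points are at distance at least $Q\rho/2$ from $v_x$. So (5.3) lies in $[0,\frac18\rho^2]$.

Next, $|\sigma G(z)-S(z)|\le|\sigma G(z)|^3/(6M^2\rho^4)$. By Hölder's inequality and (5.2), we can choose $M$ so that $\mathbb E\big[|\xi|\,|\sigma G(z)-S(z)|\big]\le\frac18\rho^2$ for all $z$.

Let $W:=f_j(x)-f_j(x')$. Whether or not $\chi(v_{x'})$ vanishes, we obtain
$$\mathbb E[\xi W]\ge\big(\tfrac78-\tfrac18-\tfrac28\big)\rho^2=\tfrac12\rho^2 .$$
Thus $\mathbb E W^2\ge\rho^4/4$, while $\mathbb E W^4=O(\rho^8)$ by (5.2). The Paley–Zygmund inequality applied to $W^2$ completes the proof. ∎

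*Proof of Theorem 3.3(a).* The summands of $f$ are independent and symmetric. So with probability at least $\frac12$, conditional on the magnitude of any given summand's difference, $|f(s)-f(t)|$ is at least that magnitude. It therefore suffices to find one summand that separates $s$ and $t$.

We may assume $v_s\ne v_t$. Choose the scale $\rho$ with $Q\rho\le|v_s-v_t|<2Q\rho$. If $\operatorname{dist}(v_t,T)>\rho/4$, then $|f_0(s)-f_0(t)|>\rho^2/16$, and we are done.

Otherwise, let $t'$ be a terminal within distance $\rho/4$ of $v_t$. The balls of radius $\rho$ around $v_s$ and $v_{t'}$ are disjoint, and both lie within distance $4Q\rho$ of either center. Let $y\in\{s,t'\}$ be the center whose ball contains fewer terminals. Then $N(y,4Q\rho)\ge2N(y,\rho)$, so $\kappa(y,\rho)\ge\kappa_0$. Hence $y\in X_j$ for an index $j$ at scale $\rho$. By (5.1), $\chi_j$ equals $1$ at $v_s$ or at $v_t$, and Lemma 5.3 applies. ∎

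## 6 Bounding the Oscillation on a Hyperedge

*Proof of Theorem 3.3(b).* Fix $e$ and $u_0\in e$. Write $\ell=\ell(e)$, $z_0=v_{u_0}$ and $h_u=v_u-z_0$ for $u\in e$. We may assume $\ell>0$, since otherwise all vectors in $e$ coincide. Let $\Delta_uF$ denote the value of $F$ at $u$ minus its value at $u_0$. It suffices to show that $\mathbb E\max_{u\in e}|\Delta_uf|=O(\sqrt\Lambda\,\ell)$.

For every $y\in V$, (2.1) gives
$$\zeta_{u,y}:=|v_u-v_y|^2-|z_0-v_y|^2=\langle h_u,\,v_u-v_y\rangle+\langle h_u,\,z_0-v_y\rangle\in[-2\ell,2\ell]. \tag{6.1}$$
In particular, $|\Delta_uf_0|\le2\ell$.

**Fine scales.** We always have $|f_j|\le M\sigma_j\rho_j^2$. Both $\rho_j$ and $\sigma_j\le2\sqrt\Lambda$ range over powers of two. So the indices with $\rho_j^2<16\ell$ contribute $O(\sqrt\Lambda\,\ell)$ in total.

**Distant indices.** Suppose that $\rho_j^2\ge16\ell$, so that $|h_u|\le\rho_j/4$. If $\operatorname{dist}(z_0,X_j)>\frac34\rho_j$, then $f_j$ vanishes on $e$ by (5.1).

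Let $\mathcal J$ be the set of remaining indices. By Lemma 5.1(1),
$$|\mathcal J|\le\sum_{j\in\mathcal J}\sigma_j^2=O(\Lambda). \tag{6.2}$$

**Expanding the cutoff and the truncation.** Fix $j=(\rho,\sigma)\in\mathcal J$. Let $\pi$ be the distribution on $X_j$ proportional to $e^{-|z_0-v_y|^2/\eta_j}$. Then
$$\Delta_uq_j=-\eta_j\ln\sum_y\pi_ye^{-\zeta_{u,y}/\eta_j}.$$
By (6.1), $|\Delta_uq_j|\le2\ell$. By (6.1) and Hoeffding's lemma,
$$\Big|\Delta_uq_j-\sum_y\pi_y\zeta_{u,y}\Big|\le\min\{4\ell,\ 2\ell^2/\eta_j\}=O(\ell\mu_j),\qquad \mu_j:=\min\{1,\Lambda\ell/\rho^2\}.$$
Moreover, $\sum_y\pi_y\zeta_{u,y}=|h_u|^2+2\langle h_u,b_j\rangle$, where $b_j:=\Pi_e(z_0-v_\pi)$ satisfies $|b_j|\le\sqrt\ell$. Taylor expansion of $\omega$ gives $|\Delta_u\chi_j|=O(\ell/\rho^2)$ and
$$\rho^2\Delta_u\chi_j=c_j\big(|h_u|^2+2\langle h_u,b_j\rangle\big)+O(\ell\mu_j).$$
Here $c_j:=\omega'(q_j(z_0)/\rho^2)=O(1)$. Both $c_j$ and $b_j$ are deterministic and independent of $u$.

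Similarly, (G3) and Taylor expansion of the sine give $|\Delta_uS_j|\le\sigma\ell$ and
$$\Delta_uS_j=\cos\Big(\frac{G_j(z_0)}{M\rho^2}\Big)\,\sigma\,\Delta_uG_j+O(\sigma\ell^2/\rho^2).$$

Substitute these expansions into $\Delta_uf_j=\chi_j(z_0)\Delta_uS_j+S_j(z_0)\Delta_u\chi_j+\Delta_u\chi_j\,\Delta_uS_j$. Uniformly in $u\in e$, we get
$$\Delta_uf_j=\alpha_j\sigma_j\Delta_uG_j+\beta_j\big(|h_u|^2+2\langle h_u,b_j\rangle\big)+O\Big(\frac{\sigma_j\ell^2}{\rho_j^2}+\ell\mu_j\frac{|S_j(z_0)|}{\rho_j^2}\Big), \tag{6.3}$$
where
$$\alpha_j:=\chi_j(z_0)\cos\frac{G_j(z_0)}{M\rho_j^2},\qquad \beta_j:=\frac{c_jS_j(z_0)}{\rho_j^2}.$$
We sum each of the three terms of (6.3) over $\mathcal J$.

**The error term.** Since $\rho_j^2\ge16\ell$, geometric summation gives $\sum_j\sigma_j\ell^2/\rho_j^2=O(\sqrt\Lambda\,\ell)$. There are $O(\ln2\Lambda)$ possible values of $\sigma_j$, and for each of them the $\mu_j$ sum to $O(\ln2\Lambda)$. By (5.2), the remaining errors have total expectation $O(\ell\ln^2 2\Lambda)=O(\sqrt\Lambda\,\ell)$.

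**The cutoff term.** The $\beta_j$ are independent and have mean zero, and $\mathbb E\beta_j^2=O(1)$ by (5.2). Hence the expected maximum over $u$ of the absolute value of this term is at most
$$\ell\;\mathbb E\Big|\sum_j\beta_j\Big|+2\sqrt\ell\;\mathbb E\Big|\sum_j\beta_jb_j\Big|=O\big(\ell\sqrt{|\mathcal J|}\big)=O(\sqrt\Lambda\,\ell).$$

**The field term.** Exchanging $g_j$ and $g_j'$ preserves the joint law, negates $G_j$, and leaves $\alpha_j\in[-1,1]$ unchanged. Perform these exchanges independently at random, and apply Fact 2.2 conditionally on the Gaussians. This gives
$$\mathbb E\max_u\Big|\sum_j\alpha_j\sigma_j\Delta_uG_j\Big|\le\mathbb E\max_u\Big|\sum_j\sigma_j\Delta_uG_j\Big|\le2\,\mathbb E\max_u\sum_j\sigma_j\Delta_uG_j .$$
The last step uses symmetry and the fact that the sum vanishes at $u_0$.

Every temperature $\theta_j=\rho_j^2/\sigma_j^2$ is an integer power of four. Indices with the same temperature have distinct values of $\sigma_j$. Let $\mathcal J_i$ contain, for each temperature, the index of $\mathcal J$ with the $i$-th largest $\sigma_j$, if there is one. Then
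$$\sum_{j\in\mathcal J_i}\sigma_j^2\le4^{1-i}\sum_{j\in\mathcal J}\sigma_j^2 .$$
Within $\mathcal J_i$ the temperatures are distinct, so Lemma 4.2 applies after sorting them in decreasing order. By (6.2),
$$\mathbb E\max_u\sum_{j\in\mathcal J}\sigma_j\Delta_uG_j\le\sum_{i\ge1}6\ell\cdot2^{1-i}\Big(\sum_{j\in\mathcal J}\sigma_j^2\Big)^{1/2}=O(\sqrt\Lambda\,\ell).$$
All contributions are $O(\sqrt\Lambda\,\ell)$, as required. ∎

## 7 Approximation Algorithms

### 7.1 The Relaxation and Its Rounding

> **SDP 7.1.** Minimize $\sum_{e\in E}w_e\ell_e$ subject to
> $$\sum_iD_i\,|v_{s_i}-v_{t_i}|^2=1,$$
> $$|\Pi_e(v_y-v_z)|^2\le\ell_e\qquad\text{for all }e\in E\text{ and }y,z\in V.$$

This is a semidefinite program of polynomial size. To see this, fix $u_0\in e$. Let $\Gamma$ be the Gram matrix of $(v_u-v_{u_0})_{u\in e}$, and let $b$ have entries $b_u=\langle v_y-v_z,\,v_u-v_{u_0}\rangle$. The constraint for $(e,y,z)$ says that $\ell_e\geq0$ and $\langle v_y-v_z,h\rangle^2\le\ell_e|h|^2$ for all $h\in L_e$. Equivalently,
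$$\begin{pmatrix}\ell_e&b^{\mathsf T}\\ b&\Gamma\end{pmatrix}\succeq0,$$
and this matrix is linear in $\ell_e$ and in the Gram matrix of the vectors $v_x$.

Given $S$ with $D(S)>0$, take the one-dimensional vectors $v_x=D(S)^{-1/2}$ for $x\in S$ and $v_x=0$ otherwise. A hyperedge in $\partial S$ has shadow $1/D(S)$. Every other hyperedge has $L_e=\{0\}$ and shadow $0$. So the optimal value satisfies $\mathsf{SDPval}\le\Phi_H$.

> **Algorithm 2 (Rounding).**
>
> 1. Solve SDP 7.1.
> 2. Sample $f$ using Algorithm 1.
> 3. Return the sparsest of the sets $S_\tau:=\{x:f(x)\le\tau\}$.

We describe the computation in real arithmetic. The case $\Phi_H=0$ is detected from the connected components. Otherwise $\Phi_H$ has polynomial bit complexity, and it suffices to carry out every step to polynomially many bits of precision. Small infeasibility is removed by mixing with a solution that has orthogonal vectors and large values $\ell_e$.

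*Proof of Theorem 3.1.* We have
$$\int w(\partial S_\tau)\,d\tau=\sum_ew_e\operatorname{osc}_ef,\qquad \int D(S_\tau)\,d\tau=\sum_iD_i|f(s_i)-f(t_i)|.$$
So the sparsity of the returned set is at most the ratio of these two sums.

Let $d_i:=|v_{s_i}-v_{t_i}|^2$, and let $R$ be the sum of $D_id_i$ over the pairs with $|f(s_i)-f(t_i)|\ge cd_i$. Then $0\le R\le1$, and $\mathbb E R\ge c$ by Theorem 3.3(a). Hence $R\ge c/2$ with probability at least $c/2$. In that event the second sum is at least $c^2/2$.

By Theorem 3.3(b) and Markov's inequality, the first sum exceeds $(4C/c)\sqrt\Lambda\cdot\mathsf{SDPval}$ with probability at most $c/4$. So with probability at least $c/4$, the returned set satisfies
$$\Phi(S)=O(\sqrt\Lambda)\cdot\mathsf{SDPval}.$$
Independent repetitions amplify the success probability. ∎

For the lower bound we use the following result.

**Fact 7.2 ([NY18]).** For every $n\ge2$, there is an instance on an $n$-vertex graph whose optimal sparsity is $\Omega(\sqrt{\log n})$ times the value of the Goemans–Linial program. That program minimizes $\sum_{\{u,u'\}\in E}w_{uu'}|v_u-v_{u'}|^2$, subject to the demand normalization of SDP 7.1 and the triangle inequalities for squared distances.

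*Proof of Theorem 3.2.* The upper bound was shown in the proof of Theorem 3.1. For the lower bound, take the instance of Fact 7.2 with $n=k$, together with an optimal Goemans–Linial solution. The triangle inequalities say that for all $y,u,u'$,
$$0\le\langle v_y-v_u,\,v_{u'}-v_u\rangle\le|v_{u'}-v_u|^2 .$$
Thus every vector projects into the segment between $v_u$ and $v_{u'}$, and $\ell(\{u,u'\})=|v_u-v_{u'}|^2$. The solution is therefore feasible for SDP 7.1 with the same value. ∎

The last computation also shows that Theorem 3.3 recovers the $O(\sqrt{\log k})$ bound of [CNR25] on the Goemans–Linial integrality gap.

### 7.2 Vertex Cuts and Cardinality-Based Costs

*Proof of Corollary 3.4.* Form a hypergraph whose nodes are the vertices and the edges of the graph. For each vertex $x$, let the hyperedge $e_x$ consist of $x$ and its incident edges, with weight equal to the cost of $x$. Keep the same demands.

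Given a set $S$ of nodes, put $x$ in $V_1$ if $e_x\subseteq S$, in $V_2$ if $e_x\cap S=\emptyset$, and in $U$ otherwise. Adjacent vertices have intersecting hyperedges, so this is a vertex cut. It has cost $w(\partial S)$ and separates every pair that $S$ separates.

Conversely, given a vertex cut $(V_1,U,V_2)$, let $S$ consist of $V_1$, all edges that meet $V_1$, and a uniformly random subset of $U$. Only hyperedges $e_x$ with $x\in U$ can be cut. Each pair separated by the vertex cut is separated by $S$ with probability at least $\frac12$. Hence $\Phi_H$ is at most twice the optimal vertex sparsity, and Theorem 3.1 applies. ∎

*Proof of Corollary 3.5.* We replace each cost function by a hypergraph cut function, in the spirit of [BCCX22]. Let $r=|e|$. By concavity, for integers $0\le a\le r/2$,
$$c_e(a)=\sum_{1\le b\le r/2}\lambda_b\min\{a,b\}\qquad\text{with all }\lambda_b\ge0 .$$
For each $b$, form a random hyperedge from $m=\lceil r/b\rceil\ge2$ independent uniform elements of $e$. A bipartition of $e$ whose smaller side has size $a$ cuts it with probability between $\frac12(1-e^{-(m-1)a/r})$ and $\min\{1,ma/r\}$. This probability is $\Theta(\min\{a,b\}/b)$, which is $\Omega(1/r)$ when $a\ge1$.

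Take $N$ such hyperedges, each of weight $b\lambda_b/N$, where $N$ is a sufficiently large constant times $n(n+\ln|E|)$. Apply the Chernoff bound, and a union bound over $e$, $b$ and the subsets of $e$. With high probability, the resulting hypergraph preserves the cost of every cut within a constant factor. Now apply Theorem 3.1. ∎
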